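# BIC consistently estimates the order of a hidden Markov model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bayesian information criterion (BIC) is strongly consistent for the number of states of every stationary ergodic hidden Markov model (HMM) on a finite alphabet. No upper bound on the order is assumed, and no positivity or identifiability condition is imposed. The same holds for emissions in a compact exponential family. The main step shows that the maximized log-likelihood ratio of an overfitted HMM is almost surely $O(\log\log n)$, improving the known $O(\log n)$ bound. Consequently the minimal consistent penalty has order $\log\log n$.

## 1. Introduction

### Setting

The emission densities range over one of the following families.

- **(F)** All probability vectors on an alphabet of $q+1\ge2$ letters.
- **(E)** The densities $f_\phi(y)=\exp(\langle\phi,T(y)\rangle-\psi(\phi))$, where $\phi$ lies in a compact subset $\Phi$ of the interior of $\{\psi<\infty\}\subset\mathbb R^q$. This includes Poisson emissions and Gaussian emissions with unknown means and variances.

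Let $\Theta_k$ be the set of all $\theta=(Q,f_1,\dots,f_k)$, where $Q$ is any $k\times k$ stochastic matrix. For a letter $y$ and a word $w=y_1\cdots y_m$, put
$$M_y(\theta)(i,j)=f_i(y)Q(i,j),\qquad M_w=M_{y_1}\cdots M_{y_m}.$$
Write $\|A\|=\max_i\sum_j|A(i,j)|$. Then $\|M_w(\theta)\|$ is the likelihood of $w$, maximized over the initial law.

The data $Y_1,Y_2,\dots$ come from a stationary HMM of this type, with densities $p_*$ and an irreducible hidden chain. Zero entries and periodicity are allowed. Every stationary ergodic HMM has such a representation. The *order* $k_*$ is the least number of states needed to represent the law of $Y$. Define
$$\Lambda_{n,k}=\log\sup_{\theta\in\Theta_k}\frac{\|M_{Y_1^n}(\theta)\|}{p_*(Y_1^n)}.$$

A penalty is *strongly consistent* if, almost surely for all large $n$, $k_*$ is the unique maximizer of $\Lambda_{n,k}-\mathrm{pen}(n,k)$ over all $k\ge1$. The BIC penalty is $\frac12\dim_k\log n$, where $\dim_k=k(k-1)+kq$.

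### Previous results

Finesso [7], Kieffer [15] and Liu and Narayan [18] built consistent order estimators from universal coding, which bounds $\Lambda_{n,k}$ by $O(\log n)$. Gassiat and Boucheron [10] proved strong consistency without a prior bound on the order, for a penalty of order $k^3\log n$. Chambaz, Garivier and Gassiat [3] treated Poisson and Gaussian emissions in the same spirit. These penalties exceed BIC. Classical asymptotics do not apply, since the likelihood ratio for one state against two already diverges in probability [11].

BIC and $\log\log n$ penalties have been analysed for Markov chains [5, 14] and for i.i.d. mixtures [13]. For HMMs, Gassiat and van Handel [13] state that "consistency of BIC (even with a prior bound on the order) remains unknown".

Later consistency theorems concern other estimators [4, 12, 16] or other model classes [22]. The BIC theorem of [21] covers regular nested HMMs and explicitly excludes estimation of the number of states. To my knowledge, the question has remained open.

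### New results

**Theorem 1.** There is an absolute constant $C_0$ such that, almost surely for all large $n$,
$$\Lambda_{n,k}\le C_0\,k^3(k+q)\log\log n\qquad\text{simultaneously for all }k\ge1 .$$

**Theorem 2.**

(a) BIC is strongly consistent.

(b) The penalty $k^4(k+q)\,\omega_n$ is strongly consistent whenever $2C_0\log\log n\le\omega_n=o(n)$.

(c) If $\limsup_n[\mathrm{pen}(n,2)-\mathrm{pen}(n,1)]/\log\log n<1$, the penalty is not strongly consistent for fair coin tosses.

Part (c) is an instance of a familiar lower bound (compare [7, 13]). It shows that the rate in $n$ is optimal. We do not claim that the powers of $k$ are optimal.

### Method

We write the likelihood in matrix form, as do Fuh and Tartakovsky [9] with a representationintroduced in [8]. An HMM likelihood is the norm of a random matrix product, so its logarithm is an additive functional of normalized vectors. They apply this to change detection at fixed parameters, where the normalized vectors form an ergodic chain.

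That ergodicity is not uniform over an overfitted model. We study all exterior powers of the product. Its approximate rank drops at no more than $k$ time scales. Between two such scales, the product splits into almost non-interacting strands, each with its own additive functional. These functionals are close to low-degree polynomials in $\theta$. This leaves only $(\log n)^{O_k(1)}$ essentially different parameters that can compete with the truth.

Sections 2–4 are deterministic. Throughout, $C$ denotes absolute constants, and a *factor* of a word is a nonempty contiguous subword.

## 2. Polynomials on a finite set

Let $S\subset\mathbb R^D$ be any finite set, and let $d\ge1$. The next lemma concerns a fixed-degree version of Dubiner's distance [6]:
$$\rho(x,x')=\sup\{|p(x)-p(x')|:\ \deg p\le d,\ |p|\le1\text{ on }S\}.$$

**Lemma 3.** Let $0<\beta\le1$. If the points of $\mathcal P\subset S$ have pairwise $\rho$-distances greater than $\beta$, then $|\mathcal P|\le(2dD/\beta)^{CD}$.

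*Proof.* We may assume $m=|\mathcal P|\ge3$. Given a nonempty $\mathcal P'\subset\mathcal P$, we construct a polynomial that peaks at one point of $\mathcal P'$.

Start with $g=1$. Suppose the two largest values of $g$ on $\mathcal P'$ satisfy $g(x)\ge g(x')>0.9\,g(x)$. Choose $p:S\to[0,1]$ of degree at most $d$ with $p(x)-p(x')\ge\beta/2$. With $h=\lceil40/\beta^2\rceil$, put
$$\chi=\sum_{j\ge h(p(x)+p(x'))/2}\binom hj p^j(1-p)^{h-j}.$$
Then $0\le\chi\le1$ on $S$. Chebyshev's inequality gives $\chi(x)\ge0.9$ and $\chi(x')\le0.1$.

Replace $g$ by whichever of $g\chi$ and $g(1-\chi)$ has the smaller sum over $\mathcal P'$. The sum is at least halved, while the maximum over $\mathcal P'$ is multiplied by at least $0.81$. After $j$ steps we have $0.81^j\le m2^{-j}$. So the procedure stops within $3\log m$ steps, with a maximum of at least $1/m$ and all other values at most $0.9$ times the maximum.

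Put $u=\lceil20\log m\rceil$. The polynomial $g^u$ is bounded by $1$ on $S$ and has degree at most $d'=Cd\beta^{-2}\log^2m$. For every choice of signs,
$$\Big|\sum_{x\in\mathcal P'}\pm g^u(x)\Big|\ge \tfrac12m^{-u}.$$

Consider the polynomials of degree at most $d'$, restricted to $S$, with the sup norm. This space has dimension $N\le(d'+1)^D$. Summation over a subset of $\mathcal P$ is a functional of norm at most $m$. Taking $\mathcal P'$ to be a symmetric difference shows that these $2^m$ functionals are $\frac12m^{-u}$-separated. Comparing volumes gives $2^m\le(1+4m^{u+1})^N$, and hence
$$m\le(Cd\beta^{-2}\log^2m)^{2D}.$$
For $v=m^{1/(2D)}$ this implies $v\le Cd\beta^{-2}D^2\log^2v\le Cd\beta^{-2}D^2\sqrt v$. The claim follows. ∎

For $f:S\to\mathbb R$, define
$$\|f\|_{S,d}=\inf\Big\{\sum_j e^{\deg(p_j)/d}\max_S|p_j|:\ f=\sum_jp_j\text{ on }S\Big\},$$
where the $p_j$ are finitely many polynomials. For matrix-valued $F$, put $\|F\|_{S,d}=\max_i\sum_j\|F(i,j)\|_{S,d}$.

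This norm is submultiplicative. It dominates $\|F(\theta)\|$ for each $\theta\in S$, with equality for constant $F$. It does not increase when $S$ shrinks or $d$ grows.

**Lemma 4.** Let $K\ge6$.

(a) $\|f\|_{S,Kd}\le e\,(\max_S|f|+2e^{-K}\|f\|_{S,d})$.

(b) $S$ has a partition into at most $(KdD)^{CD}$ cells such that, for every cell $S'$, every $\theta_0\in S'$ and **every** matrix-valued $F$,
$$\|F-F(\theta_0)\|_{S',Kd}\le\|F\|_{S,d}/K.$$

*Proof.* (a) Take a decomposition of $f$ of cost $a$. Let $p$ be the sum of its terms of degree at most $Kd$. The remaining terms have total sup norm at most $e^{-K}a$, and total cost at most $e^{1-K}a$ at parameter $Kd$. Treat $p$ as a single term.

(b) By Lemma 3, we can partition $S$ into cells of diameter at most $1/(6K)$ for the distance of degree $Kd$. If $\|f\|_{S,d}<1$, the splitting in (a) shows that $f$ oscillates by at most $1/(6K)+2e^{-K}$ on each cell. Applying (a) on the cell,
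$$\|f-f(\theta_0)\|_{S',Kd}\le e\big(1/(6K)+6e^{-K}\big)\le1/K.$$
Rescale, and apply this to each entry of $F$. ∎

## 3. Three facts about matrices

Let $\wedge^rA$ be the matrix of $r\times r$ minors of $A$. It is zero when $r$ exceeds the size of $A$. Row vectors and their wedge products carry the $\ell^1$ norm. We use the identity $\wedge^r(AB)=\wedge^rA\,\wedge^rB$ and the inequality $\|\xi\wedge\xi'\|\le\|\xi\|\|\xi'\|$. The latter gives
$$\|\wedge^rA\|\le\|A\|^r,\qquad\|\wedge^rA-\wedge^rB\|\le r\|A-B\|\max(\|A\|,\|B\|)^{r-1}.\tag{1}$$

**Lemma 5.** In a submultiplicative norm, suppose every product of consecutive $B_t$ has norm at most $K$, where $K\ge1$, and $\sum_t\|E_t\|\le\varepsilon$. Then
$$\Big\|\prod_t(B_t+E_t)-\prod_tB_t\Big\|\le K(e^{K\varepsilon}-1).$$

*Proof.* The terms with exactly $j$ factors $E_t$ contribute at most $K^{j+1}\varepsilon^j/j!$. ∎

**Lemma 6.** Let $V$ have rows $x_1,\dots,x_r$, and suppose $VJ=I$ and $\|J\|\le1$. Then every row vector $x$ satisfies
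$$\|x-xJV\|\le4r\|x_1\wedge\dots\wedge x_r\wedge x\|.$$

*Proof.* Put $x'=x-xJV$. Then $x'J=0$, and replacing $x$ by $x'$ does not change the wedge product. Choose a column $s$ of signs with $x's=\|x'\|$. The product of $\binom{V}{x'}$ and $(J,\ s/r)$ has determinant $\|x'\|/r$. Finally, $\|\wedge^{r+1}(J,\ s/r)\|\le(1+1/r)^{r+1}\le4$. ∎

The next lemma constructs the strands. It is a quantitative relative of the decomposition theorems for inhomogeneous Markov chains [2, 19].

**Lemma 7.** Let $P_1,\dots,P_m$ be $k\times k$ stochastic matrices with $\|\wedge^r(P_1\cdots P_m)\|\ge1-\varepsilon$, where $k\sqrt\varepsilon\le1/4$. For $0\le t\le m$ there are disjoint sets of states $R_{t,1},\dots,R_{t,r}$ and probability vectors $v_{t,a}$ supported on $R_{t,a}$ such that
$$v_{t-1,a}P_tG_{t,a}=(1-\delta_{t,a})v_{t,a},\qquad\delta_{t,a}\ge0,\qquad\sum_{t,a}\delta_{t,a}\le4k^2\sqrt\varepsilon .$$
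Here $G_{t,a}$ is the diagonal indicator matrix of $R_{t,a}$.

*Proof.* Choose rows $x_1,\dots,x_r$ of the product, with indices $i_1,\dots,i_r$, whose wedge product has norm at least $1-\varepsilon$. For $a\ne b$, let $o=\sum_l\min(x_a(l),x_b(l))$. Splitting off the common part gives
$$1-\varepsilon\le\|x_a\wedge x_b\|\le2o(1-o)+(1-o)^2=1-o^2.$$
Assign each state $l$ to an index $a$ maximizing $x_a(l)$. The resulting sets $R_{m,a}$ satisfy $x_a(R_{m,a}^c)\le k\sqrt\varepsilon$.

Let $R_{t,a}$ consist of the states at time $t$ from which the chain ends in $R_{m,a}$ with probability greater than $1/2$. These sets are disjoint. Start the chain at $i_a$ and stop at the first $t$ at which it is outside $R_{t,a}$. This shows that such an exit has probability at most $2k\sqrt\varepsilon$.

Let $v_{t,a}$ be the law at time $t$, given no exit so far. Then $\prod_t(1-\delta_{t,a})\ge1-2k\sqrt\varepsilon$, so $\sum_t\delta_{t,a}\le4k\sqrt\varepsilon$. ∎

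## 4. A covering theorem for matrix products

Let $\lambda$ exceed a sufficiently large absolute constant, and suppose $k+1$, $D$ and $\log n$ are at most $\lambda$. Let $S\subset\mathbb R^D$ be finite. Let $\mathcal W$ be a set of nonempty words of length at most $n$, closed under taking factors. Suppose each letter $y\in\mathcal W$ and each $\theta\in S$ has a positive $k\times k$ matrix $M_y(\theta)$.

Call $w$ *$r$-degenerate for $\theta$* if
$$\|\wedge^rM_w(\theta)\|\le e^{-\lambda^3}\|M_w(\theta)\|^r.$$
No word is $1$-degenerate, and every word is $(k+1)$-degenerate.

**Proposition 8.** Let $1\le\sigma\le k$, and let $L_1=n,L_2,\dots,L_{\sigma+1}$ be positive integers. Assume the following for all $\theta,\theta'\in S$, $w\in\mathcal W$ and $1\le r\le\sigma$.

- **(A)** Each $\log M_y(\theta)(i,j)$ is affine in $\theta$ and has absolute value at most $\lambda$.
- **(B)** $\|M_w(\theta)\|\le e^\lambda\|M_w(\theta')\|$.
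- **(C)** If $|w|\ge L_{r+1}$, then $w$ has an $(r+1)$-degenerate factor for $\theta$. If $|w|\le L_r$, then $w$ has at most $\lambda$ disjoint $r$-degenerate factors for $\theta$.

Then there is $\mathcal R\subset S$ such that
$$\log|\mathcal R|\le C\sigma D(\sigma\log\lambda+\log L_{\sigma+1})$$
and $\max_S\|M_w\|\le2\max_{\mathcal R}\|M_w\|$ for all $w\in\mathcal W$.

By (A), for any nonzero column $x\ge0$ the entries of $M_wx$ are within a factor $e^{2\lambda}$ of each other. Hence
$$\|M_{ww'}\|\ge e^{-2\lambda}\|M_w\|\|M_{w'}\|.\tag{2}$$

Put $\eta=\lambda^{-2}$. Call $S'\subset S$ *$(L,d)$-flat* if
$$\Big\|\frac{M_w(\cdot)(i,j)}{M_w(\theta_0)(i,j)}-1\Big\|_{S',d}\le\eta$$
for all $\theta_0\in S'$, all $i,j$, and all $w\in\mathcal W$ with $|w|\le L$. The main step passes from one scale to the next at a cost that does not depend on their ratio.

**Lemma 9.** For $1\le r\le\sigma$, every $(L_{r+1},d)$-flat set $S_0$ has a partition into at most $(\lambda d)^{CD}$ sets that are $(L_r,\lambda^{38}d)$-flat.

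*Proof.* Partition $S_0$ by Lemma 4(b), with degree $\lambda^2d$ and $K=\lambda^6$. Partition each resulting cell $S_1$ again, with degree $\lambda^8d$ and $K=\lambda^{30}$. The number of cells is as claimed.

Fix a final cell $S_2\subset S_1$, a point $\theta_0\in S_2$, a word $w\in\mathcal W$ with $|w|\le L_r$, and a state $j$.

**Step 1: normalization.** Write $w=w_1\cdots w_{N+1}$, where $N\ge0$, the first $N$ blocks have length $L_{r+1}$, and $1\le|w_{N+1}|\le L_{r+1}$. For $0\le t\le N$, let $\Gamma_t$ be the diagonal matrix formed from column $j$ of $M_{w_{t+1}\cdots w_{N+1}}(\theta_0)$. Put
$$A_t=\Gamma_{t-1}^{-1}M_{w_t}\Gamma_t,\qquad g=\Gamma_N^{-1}M_{w_{N+1}}e_j,\qquad P_t=A_t(\theta_0).$$
Then $P_t$ is stochastic, $g(\theta_0)=\mathbf 1$, and
$$\frac{M_w(\theta)(i,j)}{M_w(\theta_0)(i,j)}=(A_1\cdots A_Ng)_i(\theta).\tag{3}$$
Flatness of $S_0$ gives
$$\|A_t(i,l)-P_t(i,l)\|_{S_0,d}\le\eta P_t(i,l),\qquad\|g\|_{S_0,d}\le1+\eta.\tag{4}$$

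For an interval $I=(s,t]$, write $A_I=A_{s+1}\cdots A_t$, and similarly for other products. Let $\varrho$ be the largest diagonal entry of $\Gamma_t$ divided by the smallest diagonal entry of $\Gamma_s$. For every $p\ge1$,
$$e^{-4\lambda p}\varrho^p\|\wedge^pM_{w_I}\|\le\|\wedge^pA_I\|\le\varrho^p\|\wedge^pM_{w_I}\|.$$
Taking $p=1$ at $\theta_0$ and using (B) gives $e^{-\lambda}\le\varrho\|M_{w_I}\|\le e^{5\lambda}$ on $S_0$. So $\|\wedge^pA_I\|$ is within a factor $e^{5\lambda p}$ of $\|\wedge^pM_{w_I}\|/\|M_{w_I}\|^p$.

Together with (2) and (C), this gives three facts for each $\theta\in S_0$:

- **(P1)** $\|A_I(\theta)\|\le e^{5\lambda}$.
- **(P2)** $\|\wedge^{r+1}A_t(\theta)\|\le e^{9\lambda(r+1)-\lambda^3}\le e^{-2\lambda}$.
- **(P3)** At most $\lambda$ disjoint intervals $I$ satisfy $\|\wedge^rA_I(\theta)\|\le e^{-2\lambda^3}$.

**Step 2: cutting the product.** Put $\varepsilon=\lambda^{-20}$. Scan the blocks from the left, ending an interval $I$ as soon as $\|\wedge^rP_I\|<1-\varepsilon$. The union of $\lceil2\lambda^{23}\rceil$ consecutive completed intervals satisfies the inequality in (P3) at $\theta_0$. Thus at most $3\lambda^{24}$ intervals are completed.

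Detach the last block from each completed interval. Now $A_1\cdots A_Ng$ is a product of at most $\lambda^{25}$ terms. Each is $g$, a single $A_t$, or an $A_I$ with $\|\wedge^rP_I\|\ge1-\varepsilon$. We will prove that terms of the last kind satisfy
$$\|A_I\|_{S_1,\lambda^8d}\le\lambda.\tag{5}$$
The other terms satisfy this bound by (4).

Given (5), Lemma 4(b) puts each term within $\lambda^{-29}$ of its value at $\theta_0$, in the norm $\|\cdot\|_{S_2,\lambda^{38}d}$. Those values have norm $1$. Therefore
$$\|A_1\cdots A_Ng-\mathbf 1\|_{S_2,\lambda^{38}d}\le(1+\lambda^{-29})^{\lambda^{25}}-1\le\eta,$$
and (3) proves the lemma. It remains to prove (5).

**Step 3: separating the strands.** Relabel $I=(0,m]$ and apply Lemma 7. Put $\delta_t=e^{-2\lambda}+\sum_a\delta_{t,a}$. Since $m\le e^\lambda$, we have $\sum_t\delta_t\le\lambda^{-7}$.

Define functions of $\theta$ by $x_{0,a}=v_{0,a}$ and
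$$x_{t,a}=\frac{v_{t-1,a}A_tG_{t,a}}{v_{t-1,a}A_tG_{t,a}\mathbf 1},\qquad c_{t,a}=x_{t-1,a}A_tG_{t,a}\mathbf 1.$$
At $\theta_0$ these equal $v_{t,a}$ and $1-\delta_{t,a}$.

Let $V_t$ have rows $x_{t,a}$. Let $J_t$ have as columns the indicators of the sets $R_{t,a}$. Then $V_tJ_t$ is the identity and $\|J_t\|\le1$. Write
$$V_{t-1}A_tJ_t=Z_t+O_t,\qquad Z_t=\operatorname{diag}(c_{t,1},\dots,c_{t,r}),$$
so that $O_t$ has zero diagonal. Finally, put
$$U_t=A_tJ_t-J_{t-1}O_t,\qquad B_t=U_tV_t,\qquad E_t=A_t-B_t.$$
By construction, $V_{t-1}U_t=Z_t$.

By (4), each entry of $x_{t,a}$ is the corresponding entry of $v_{t,a}$ times a function within $3\eta$ of $1$ in $\|\cdot\|_{S_0,d}$. In that norm, therefore,
$$\|c_{t,a}-1\|\le6\eta,\quad\|O_t\|\le2\delta_t,\quad\|U_t\|,\|V_t\|\le1+3\eta,\quad\|E_t\|\le3.\tag{6}$$

Pointwise, $E_t$ is much smaller. Fix $\theta\in S_0$ and a row $x$ of $A_t(\theta)$. By (P2),
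$$\|v_{t-1,1}A_t\wedge\dots\wedge v_{t-1,r}A_t\wedge x\|\le\delta_t.$$
By (4), $v_{t-1,a}A_t=\mu_a(x_{t,a}+\xi_a)$ with $\mu_a\ge1-2\eta$ and $\|\xi_a\|\le2\delta_t$. Since $r\eta\le1/\lambda$, it follows that
$$\|x_{t,1}\wedge\dots\wedge x_{t,r}\wedge x\|\le Cr\delta_t.$$
Lemma 6 gives $\|A_t-A_tJ_tV_t\|\le Cr^2\delta_t$. Adding the term $J_{t-1}O_tV_t$,
$$\|E_t(\theta)\|\le\lambda^3\delta_t,\qquad\sum_t\|E_t(\theta)\|\le\lambda^{-4}.\tag{7}$$

**Step 4: bounding the additive functionals.** For $I'=(s,t]\subset I$, put $F_{a,I'}=\sum_{u\in I'}\log c_{u,a}$. Then
$$B_{I'}=U_{s+1}Z_{s+1}^{-1}\operatorname{diag}\big(e^{F_{1,I'}},\dots,e^{F_{r,I'}}\big)V_t.\tag{8}$$
We claim that
$$|F_{a,I'}(\theta)|\le\lambda^5\qquad\text{for all }\theta\in S_0.\tag{9}$$

For the upper bound, observe that
$$\prod_{u\in I'}\frac{B_uG_{u,a}}{c_{u,a}}=\frac{U_{s+1}e_a\,x_{t,a}}{c_{s+1,a}}.$$
This matrix has norm at most $2$. It has norm at least $1$ because it maps $x_{s,a}$ to $x_{t,a}$. Lemma 5, (7), nonnegativity of the $A_u$, and (P1) give
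$$\tfrac12e^{F_{a,I'}}\le\Big\|\prod_{u\in I'}A_uG_{u,a}\Big\|\le\|A_{I'}\|\le e^{5\lambda}.$$
Thus $F_{a,I'}\le6\lambda$.

For the lower bound, (6) and (8) show that consecutive products of the matrices $\wedge^rB_u/\det Z_u$ have norm at most $2$. By (1) and (7), replacing $B_u$ by $A_u$ perturbs these matrices by at most $C\lambda^{-3}$ in total. Lemma 5 gives
$$\|\wedge^rA_{I'}\|\le3\exp\Big(\sum_aF_{a,I'}\Big).$$
Each increment satisfies $|\log\det Z_u|\le1$. If $\sum_aF_{a,I'}<-3\lambda^4$, then $I'$ contains more than $\lambda$ disjoint intervals on each of which the corresponding sum is at most $-2\lambda^3-2$. This contradicts (P3). So $\sum_aF_{a,I'}\ge-3\lambda^4$, which together with the upper bound proves (9).

**Step 5: returning to the polynomial norm.** By (6) and the power series of the logarithm, $\|F_{a,I'}\|_{S_0,d}\le m\le e^\lambda$. Apply Lemma 4(a) with $K=\lambda^2$ to $F_{a,I'}$ and to each entry of $E_t$. Using (6), (7), (9) and $\delta_t\ge e^{-2\lambda}$, we get
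$$\|F_{a,I'}\|_{S_0,\lambda^2d}\le\lambda^6,\qquad\sum_t\|E_t\|_{S_0,\lambda^2d}\le3\lambda^4\sum_t\delta_t\le1.$$

By the choice of $S_1$,
$$\|F_{a,I'}-F_{a,I'}(\theta_0)\|_{S_1,\lambda^8d}\le1.$$
Since $F_{a,I'}(\theta_0)\le0$, it follows that $\|e^{F_{a,I'}}\|_{S_1,\lambda^8d}\le e$. Now (6) and (8) give $\|B_{I'}\|_{S_1,\lambda^8d}\le3$ for every $I'\subset I$. Lemma 5 yields $\|A_I\|_{S_1,\lambda^8d}\le3e^3\le\lambda$. This is (5). ∎

*Proof of Proposition 8.* By (A), $\|\log M_y(i,j)\|_{S,1}\le e\lambda$. Apply Lemma 4(b) with $d=1$ and $K=\lambda^4L_{\sigma+1}$.

For $|w|\le L_{\sigma+1}$, the ratio $M_w(\theta)(i,j)/M_w(\theta_0)(i,j)$ is a convex combination, with constant coefficients, of ratios of path weights. On a cell, the logarithm of each path ratio has norm at most $e\lambda^{-3}$. So each cell is $(L_{\sigma+1},K)$-flat.

Apply Lemma 9 for $r=\sigma,\dots,1$. All degrees are at most $\lambda^{42\sigma}L_{\sigma+1}$, so the number of final cells satisfies the stated bound. These cells are flat at length $L_1=n$. Choose one point from each. ∎

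## 5. Discretizing the model

We return to HMMs and put $D=k(k+q+1)$. Note that $k\le\dim_k\le D\le3\dim_k$.

Let $\gamma\in(0,1/20)$ be an absolute constant, to be fixed in Lemma 12. Call a state $j$ a *hub* if all $Q(i,j)$, all $Q(j,i)$ and, in case (F), all $f_j(y)$ are at least $n^{-3\gamma}$.

**Lemma 10.** There is a constant $C_1$, depending only on the emission family, with the following property. For all large $n$ and all $k$, there is a finite set $\mathcal N=\mathcal N_{n,k}$ of $k$-state HMM parameters such that:

(a) $\sup_{\Theta_k}\|M_w\|\le e^{C_1D}\max_{\mathcal N}\|M_w\|$ whenever $|w|\le n$.

(b) $|\mathcal N|\le N_{n,k}:=e^{C_1D}n^{\dim_k/2}\min(k,n)^{-k(k-1)/2}$. In particular, $|\mathcal N|\le n^D$.

(c) If $k\le\log n$, all transition probabilities, and all emission probabilities in case (F), are at least $1/(4n)$. Moreover, at most $N_{n,k}n^{-\gamma k/2}$ members of $\mathcal N$ have no hub.

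In case (E), the emission parameters lie in a fixed compact neighbourhood of $\Phi$ inside the interior of $\{\psi<\infty\}$.

*Proof.* **Rounding.** For a probability vector $p$ on $b$ symbols, put
$$a_j=\lfloor\sqrt{np_j}\rfloor+1,\qquad u_j=a_j^2/n,\qquad p'_j=u_j\Big/\sum_lu_l.$$
Using $\log x\le x-1$ twice,
$$\sum_jp_j\log\frac{p_j}{p'_j}\le\sum_j\frac{(u_j-p_j)^2}{u_j}\le\frac{4b}n.\tag{10}$$
Let $\mathcal N$ use all such vectors $p'$ for the rows of $Q$, and for the emissions in case (F). In case (E), use the vertices of those cubes of the grid $n^{-1/2}\mathbb Z^q$ that meet $\Phi$.

**Approximation.** Fix $\theta$ with positive likelihood and a maximizing initial state. By Jensen's inequality, as in [1], the change in log-likelihood from $\theta$ to $\theta'$ is at least the posterior mean under $\theta$ of the change in complete-data log-likelihood. This mean is a sum over rows of $Q$ and emission laws.

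Each multinomial term has expected counts totalling at most $n$. Round the vector of normalized counts. By (10), the term is then at least $-4b$.

In case (E), round $\phi$ randomly to a vertex $\phi'$ of its cube, with $\mathbb E\phi'=\phi$. Then $\mathbb E\psi(\phi')\le\psi(\phi)+O(1/n)$, so some vertex loses only $O(1)$. This proves (a).

**Counting.** If $b>n$, then $\sum_ja_j\le2b$, which leaves at most $4^b$ vectors $a$.

If $b\le n$, put $h=\sqrt{n/b}$, so that $\sum_ja_j\le2bh$. Choose an index $j_0$ maximizing $p_j$. The number of choices for the other coordinates of $a$ is at most
$$e^{2b}\Big(\sum_{a\ge1}e^{-a/h}\Big)^{b-1}\le e^{2b}h^{b-1}.\tag{11}$$
Given those coordinates, $np_{j_0}$ is at least $h^2$ and lies in an interval of length $4bh$. This leaves at most $2b+1$ choices for $a_{j_0}$. There are thus at most $C^bh^{b-1}$ vectors. The grid in case (E) has $O(n^{q/2})$ points, and (b) follows.

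For (c), note that $\sum_ja_j^2\le4n$. Hence $p'_j\ge1/(4n)$, and for large $n$ the inequality $p'_j<n^{-3\gamma}$ forces $a_j\le n^{-\gamma}h$. This never holds for $j=j_0$. Each prescribed coordinate of this kind improves (11) by a factor $n^{-\gamma}$.

A parameter without a hub has at least $k/2$ such coordinates, since each coordinate involves at most two states. There are at most $2^D$ ways to prescribe them. ∎

## 6. Typical samples

In this section $n$ is a large power of $2$ and $k\le\log n$. Put
$$H=\lceil(\log n)^4\rceil,\qquad\lambda=H^6.$$

**Lemma 11.** For every measurable set $\mathcal D$ of words, there is a deterministic $L(\mathcal D)\in\{H^2,2H^2,4H^2,\dots,2nH^2\}$ such that, with probability at least $1-2n2^{-H}$:

(i) every factor of $Y_1^n$ of length at least $L(\mathcal D)$ has a factor in $\mathcal D$;

(ii) every factor of $Y_1^n$ of length at most $L(\mathcal D)$ has at most $H^4$ disjoint factors in $\mathcal D$.

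The required size of $n$ does not depend on $\mathcal D$.

*Proof.* Let $\pi(\ell)$ be the probability that $Y_1^\ell$ has a factor in $\mathcal D$, maximized over the initial state of the true chain. Let $\ell$ be the least power of $2$ with $\pi(\ell)>1/2$ or $\ell=2n$. Put $L(\mathcal D)=H^2\ell$.

For (i), we may assume $\ell<2n$. By irreducibility, there are constants $n_*$ and $c_*>0$ such that any $n_*+\ell$ consecutive letters have a factor in $\mathcal D$ with conditional probability at least $c_*$, given the past. So a window of length $H^2\ell$ has no such factor with probability at most
$$(1-c_*)^{\lfloor H^2/(n_*+1)\rfloor}\le2^{-H}.$$

For (ii), we may assume $\ell>1$, so that $\pi(\ell/2)\le1/2$. Apply the strong Markov property at the ends of successive earliest-ending occurrences. A window of length $\ell/2$ has $H$ disjoint factors in $\mathcal D$ with probability at most $2^{-H}$. A window of length $H^2\ell$ consists of $2H^2$ of these shorter windows. If none has $H$ occurrences, the total is at most $2H^3$, including occurrences that cross boundaries.

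Take a union bound over starting positions. ∎

Let $z(w)=\max_{\theta\in\mathcal N}\|M_w(\theta)\|$, which is submultiplicative. For $\theta\in\mathcal N$, define
$$\mathcal D_{\theta,0}=\{w:\|M_w(\theta)\|<8^{-H}z(w)\}.$$
For $2\le r\le k$, let $\mathcal D_{\theta,r}$ be the set of words that are $r$-degenerate for $\theta$.

Let $\mathcal T_{n,k}$ be the set of words $y$ of length $n$ with $p_*(y)>0$ that satisfy the following conditions.

- **(T1)** $|\log M_{y_t}(\theta)(i,j)|\le H$ for all $t,i,j$ and all $\theta\in\mathcal N$.
- **(T2)** $z(y_{s+1}^t)\le2^Hp_*(y_1^t)/p_*(y_1^s)$ for all $0\le s<t\le n$.
- **(T3)** Both conclusions of Lemma 11 hold for all the sets $\mathcal D_{\theta,r}$ just defined.

Condition (T1) always holds in case (F). In case (E), it holds when $\max_t|T(y_t)|\le(\log n)^2$, and $|T(Y_1)|$ has an exponential moment.

Each row sum of $M_w(\theta)$ is a probability density on words of a given length. By Markov's inequality, (T2) fails with probability at most $n^2k|\mathcal N|2^{-H}$. Since $\log|\mathcal N|=O((\log n)^3)$, a union bound gives
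$$\mathbb P(Y_1^n\notin\mathcal T_{n,k})\le n^{-2}.\tag{12}$$

Call a nonempty deterministic set $\mathcal R\subset\mathcal N$ *sufficient* if
$$z(y_1^m)\le\max\Big\{p_*(y_1^m),\ 2\max_{\theta\in\mathcal R}\|M_{y_1^m}(\theta)\|\Big\}$$
for all $y\in\mathcal T_{n,k}$ and $n/2\le m\le n$.

**Lemma 12.** There are sufficient sets $\mathcal R$ and $\mathcal R'$ with
$$\log|\mathcal R|\le Ck^2D\log\log n,\qquad|\mathcal R'|\le n^{\dim_k/8}+N_{n,k}n^{-\gamma k/2}.$$

*Proof.* Call $\theta\in\mathcal N$ *competitive* if $\|M_{y_1^m}(\theta)\|\ge p_*(y_1^m)$ for some $y\in\mathcal T_{n,k}$ and some $m\in[n/2,n]$. This property is deterministic, and only competitive parameters need to be covered. Let $\mathcal W$ be the set of all factors of members of $\mathcal T_{n,k}$. We check the hypotheses of Proposition 8.

**Hypothesis (A).** Use the coordinates $(\log Q(i,j),\log f_i(y))$ in case (F), and $(\log Q(i,j),\phi_i,\psi(\phi_i))$ in case (E). They embed $\mathcal N$ in $\mathbb R^D$ and make the log-entries affine. Condition (T1) gives (A), and also gives (2) with $H$ in place of $\lambda$.

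**Hypothesis (B).** Let $\theta$ be competitive, with witness $y_1^m$. Suppose this word had a factor in $\mathcal D_{\theta,0}$. Applying (T2) to that factor and to the parts before and after it would give $\|M_{y_1^m}(\theta)\|<p_*(y_1^m)$, a contradiction.

By (T3), it follows that $L(\mathcal D_{\theta,0})>n/2$. Again by (T3), every $w\in\mathcal W$ has at most $2H^4+1$ disjoint factors in $\mathcal D_{\theta,0}$.

By (T1), no single letter of $w$ lies in $\mathcal D_{\theta,0}$. Repeatedly remove the shortest prefix lying in $\mathcal D_{\theta,0}$, and detach its last letter. This splits $w$ into at most $4H^4+3$ words outside $\mathcal D_{\theta,0}$. By (2),
$$z(w)\ge\|M_w(\theta)\|\ge e^{-5H(4H^4+3)}z(w)\ge e^{-\lambda}z(w).$$
So (B) holds on the competitive set.

**Hypothesis (C), and the set $\mathcal R$.** Group the competitive parameters by the values $L_r=L(\mathcal D_{\theta,r})$, $2\le r\le k$. There are at most $(\log_2n+2)^k$ groups. In each group, (T3) gives (C) with $\sigma=k$ and $L_{k+1}=1$. Since $\log\lambda\le25\log\log n$, Proposition 8 gives $\mathcal R$.

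**The set $\mathcal R'$.** For $k=1$, take $\mathcal R'=\mathcal R$. For $k\ge2$, we first show that
$$L(\mathcal D_{\theta,2})\le n^{11\gamma}\qquad\text{if $\theta$ has a hub}.\tag{13}$$
Let $j$ be a hub and put $\alpha=n^{-3\gamma}$. Call a letter $y'$ *good* if $f_j(y')\ge\alpha\max_if_i(y')$. In case (F), every letter is good. In case (E), a letter emitted by any true state is good with probability $1-o(1)$, uniformly in $\theta$. For good $y'$,
$$\alpha^3\le\frac{M_{yy'}(i,l)}{f_i(y)\max_uf_u(y')}\le1.\tag{14}$$

Choose a power of two $\ell\in[n^{10\gamma},2n^{10\gamma}]$, and split $w=Y_1^\ell$ into pairs. From any initial state, with probability greater than $1/2$, at least $\ell/4$ pairs end in a good letter.

Normalize as in Step 1 of Lemma 9, now with terminal vector $\mathbf 1$. This writes
$$M_w=\operatorname{diag}(M_w\mathbf 1)P_1\cdots P_{\ell/2}$$
with stochastic $P_t$. By (14), for a pair ending in a good letter, all rows of $P_t$ dominate a common measure of mass $\alpha^3$. So any two rows $x,x'$ of $P_1\cdots P_{\ell/2}$ satisfy
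$$\|x\wedge x'\|\le\|x-x'\|\le2\exp(-n^\gamma/4)\le e^{-\lambda^3}.$$
Thus $w$ is $2$-degenerate. The construction in Lemma 11 gives $L(\mathcal D_{\theta,2})\le H^2\ell$, which proves (13).

Group the competitive parameters that have a hub by $L_2$ alone, and apply Proposition 8 with $\sigma=1$. By (13), at most $n^{C\gamma D}$ representatives are needed for large $n$. Fix $\gamma$ so that $C\gamma\le1/24$. Then this number is at most $n^{\dim_k/8}$. Add all parameters without a hub, and use Lemma 10(c). ∎

## 7. Proofs of the theorems

For each large dyadic $n$, choose sufficient sets $\mathcal R_{n,k}$ for $k\le\log n$. Put $\mathcal R_{n,k}=\mathcal N_{n,k}$ for $k>\log n$.

For a fixed parameter and initial state, the likelihood ratio against $p_*$ is a nonnegative supermartingale with mean at most $1$. The maximal inequality gives
$$\mathbb P\Big(\sup_m\max_{\theta\in\mathcal R_{n,k}}\frac{\|M_{Y_1^m}(\theta)\|}{p_*(Y_1^m)}\ge k^3|\mathcal R_{n,k}|\log^2n\Big)\le\frac1{k^2\log^2n}.$$
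This is summable over all $k$ and dyadic $n$. Combine it with (12), Lemma 10(a) and the Borel–Cantelli lemma. Almost surely, for all large dyadic $n$, all $m\in[n/2,n]$ and all $k$,
$$\Lambda_{m,k}\le\log|\mathcal R_{n,k}|+(C_1+2)D+2\log\log n.\tag{15}$$

### Proof of Theorem 1

Use the sets $\mathcal R$ of Lemma 12 in (15). For $k>\log n$, use $\log|\mathcal N|\le D\log n\le kD$. Once $\log\log n\ge C_1+2$, both cases give
$$\Lambda_{m,k}\le Ck^2D\log\log m$$
with $C$ absolute. Finally, $D\le2k(k+q)$. ∎

### Large orders and small orders

For BIC we also need a bound with the right dependence on large $k$.

**Lemma 13.** There is a constant $k_0$ such that, almost surely for all large $m$,
$$\Lambda_{m,k}\le\Big(\frac{\dim_k}2-\frac{\gamma k}4\Big)\log m\qquad\text{for all }k\ge k_0.$$

*Proof.* Use the sets $\mathcal R'$ in (15), together with $\log n\le\log m+1$. For $k\le\log n$ and large $n$, $\Lambda_{m,k}$ is at most the larger of $\frac14\dim_k\log m$ and
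$$\frac{\dim_k-\gamma k}2\log m+(2C_1+4)D-\frac{k(k-1)}2\log k+2\log\log n.$$
Choose $k_0$ so that the two middle terms have nonpositive sum for $k\ge k_0$. Both quantities then satisfy the claimed bound for large $n$.

For $k>\log n$, Lemma 10(b) and (15) give
$$\Lambda_{m,k}\le\frac{\dim_k}2\log m+(2C_1+3)D-\frac{k(k-1)}2\log\log n\le\frac{\dim_k}2\log m-k^2.$$
Since $k^2\ge k\log m$, the claim follows. ∎

Underestimation is excluded by a standard argument (compare [17]). We include it because our models may be reducible.

**Lemma 14.** If $k<k_*$, then $\limsup_n\Lambda_{n,k}/n<0$ almost surely.

*Proof.* Fix $\theta\in\Theta_k$. Let $\bar P$ be its law with uniform initial distribution, and let $\bar p$ denote its densities.

Under $\bar P$, the hidden chain enters a closed irreducible class, and time averages converge to those of the stationary HMM on that class. There are finitely many classes, and none of their laws is the true law, because $k<k_*$. Hence $\bar P$ is singular with respect to the true law. So the relative entropy of the true $m$-dimensional marginal with respect to that of $\bar P$ tends to infinity.

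Since $\|M_w(\theta)\|\le k\bar p(w)$, we can choose $m$, coprime to the period of the true chain, with
$$\mathbb E\log\frac{\|M_{Y_1^m}(\theta)\|}{p_*(Y_1^m)}<-1.$$
For each fixed length, the positive part of $\Lambda_{m,k}$ is integrable. Indeed, it takes finitely many values in case (F), and it is $O(\sum_{t\le m}(1+|T(Y_t)|))$ in case (E). By continuity and monotone convergence, the displayed inequality persists when the numerator is replaced by its supremum over a small neighbourhood $O$ of $\theta$.

Cut $Y_1^n$ into blocks of length $m$, the last possibly incomplete. The sequence of complete blocks is ergodic, and the incomplete block contributes a factor of at most $e^{o(n)}$. So, eventually,
$$\sup_O\|M_{Y_1^n}\|\le e^{-n/m}\prod_{\text{blocks }w}p_*(w).$$
The ratio $\prod_wp_*(w)/p_*(Y_1^n)$ is a nonnegative supermartingale, hence almost surely bounded. Finitely many neighbourhoods $O$ cover the compact set $\Theta_k$. ∎

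### Proof of Theorem 2

We have $\Lambda_{n,k_*}\ge0$ almost surely. In (a) and (b), the penalty is $o(n)$ for fixed $k$, so Lemma 14 excludes every $k<k_*$.

**(a)** Choose $k_1\ge k_0$ with $\gamma k_1/4>\dim_{k_*}/2$. By Lemma 13, eventually every $k\ge k_1$ satisfies
$$\Lambda_{n,k}-\tfrac12\dim_k\log n<-\tfrac12\dim_{k_*}\log n.$$
For the finitely many $k$ with $k_*<k<k_1$, Theorem 1 gives $\Lambda_{n,k}=O(\log\log n)$, while the penalty exceeds that of $k_*$ by at least $\frac12\log n$.

**(b)** For all $k>k_*$,
$$\mathrm{pen}(n,k)-\mathrm{pen}(n,k_*)\ge k^3(k+q)\omega_n.$$
By Theorem 1, this eventually exceeds $\Lambda_{n,k}$ for all such $k$ simultaneously.

**(c)** Let the $Y_t$ be independent uniform signs. Put $S_n=\sum_{t\le n}Y_t$ and $S'_n=\sum_{2\le t\le n}Y_{t-1}Y_t$. Then $\Lambda_{n,1}=(1+o(1))S_n^2/(2n)$. Symmetric binary Markov chains are two-state HMMs, so $\Lambda_{n,2}\ge(S'_n)^2/(2n)$.

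Stout's theorem [20] states that a martingale with stationary ergodic increments of variance $1$, divided by $\sqrt{2n\log\log n}$, has upper limit $1$ almost surely. Apply it to $aS_n+bS'_n$ for a countable dense set of unit vectors $(a,b)$ containing $(0,1)$.

All limit points of $(S_n,S'_n)/\sqrt{2n\log\log n}$ then lie in the unit disc, and the second coordinate has upper limit $1$. Hence $(0,1)$ is a limit point, and
$$\limsup_n\frac{\Lambda_{n,2}-\Lambda_{n,1}}{\log\log n}\ge1\quad\text{almost surely}.$$
So order $2$ beats the true order $1$ infinitely often. ∎

**Remark.** Theorem 1 and Theorem 2(a), (b) also hold if the likelihood is maximized only over stationary initial laws. The upper bounds remain valid, and $\Lambda_{n,k_*}\ge0$ still holds because Cesàro averaging turns a minimal representation into a stationary one.
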